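\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tS}{\widetilde{\mathfrak{S}}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\NH}{\mathrm{NH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ev}{\mathrm{ev}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Splendid equivalences and double covers of symmetric groups}
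\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct splendid Rickard equivalences between blocks of the double covers of
the symmetric and alternating groups, for every prime $p$, over the Witt vectors
of $\F_{p^2}$. For $p=2$, they relate any two blocks of the same positive weight
in the same family. For odd $p$, they relate any two spin blocks of the same
positive weight and the same type, in either family. We show that the Witt
vectors cannot in general be replaced by $\Z_p$, and we give the statement which
does hold over $\Z_p$ for odd $p$. It follows that all blocks of these groups
satisfy Brou\'e's Abelian Defect Conjecture, in its splendid form and over an
arbitrary complete discrete valuation ring of characteristic zero.
\end{abstract}
\maketitle

\section{Introduction}

A perfect isometry between two blocks, in the sense of M. Brou\'e \cite{Broue},
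is expected to come from an equivalence of derived categories. The splendid
equivalences of J. Rickard \cite{Rickard} are stronger still, since they also
identify the defect groups, the fusion systems and the local character theory of
the blocks. For symmetric groups, the picture is complete. Blocks of the same
weight are perfectly isometric by a theorem of M. Enguehard \cite{Enguehard},
and splendidly Rickard equivalent by a theorem of J. Chuang and R. Rouquier
\cite{CR}.

For the double covers $\tS_n$ and $\tA_n$ of the symmetric and alternating
groups, and for odd $p$, the corresponding derived equivalences were conjectured
by R. Kessar and M. Schaps \cite{KS}. The perfect isometries were constructed by
O. Brunat and J.-B. Gramain \cite{BG}. Derived equivalences over an
algebraically closed field of odd characteristic were then obtained by
J. Brundan and A. Kleshchev \cite{BK}, and by M. Ebert, A. Lauda and L. Vera
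\cite{ELV}. Together with work of Kleshchev and M. Livesey on RoCK blocks
\cite{KL1}, this proved Brou\'e's Abelian Defect Conjecture for spin blocks over
such a field.

Two questions were left open. The first is whether the equivalences exist over a
discrete valuation ring, and are splendid. Brou\'e's conjecture was proved in
this form for RoCK blocks by Kleshchev and Livesey \cite{KL2}, and over $\Z_p$
by Y. Du and X. Huang \cite{DH}. For the other spin blocks it is recorded as
open in \cite{KL2}, and a splendid version of the Kessar--Schaps conjecture is
proposed in \cite{DH}. The second question concerns the prime $2$, which is
excluded from \cite{BG}, \cite{BK} and \cite{ELV}. A $2$-block contains both
spin and non-spin characters. Apart from blocks of small weight, even the
existence of perfect isometries seems not to have been known.

We settle both questions. Over the ring $W(\F_{p^2})$ of Witt vectors, we prove
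the following (Theorem~\ref{th:main} and Corollary~\ref{cor:main}). \emph{If
$p=2$, any two blocks of $\tS_n$ and $\tS_m$ of the same weight are splendidly
Rickard equivalent, and so are any two blocks of $\tA_n$ and $\tA_m$ of the same
positive weight. If $p$ is odd, any two spin blocks of the same positive weight
and the same type are splendidly Rickard equivalent.} Here the type of a spin
block is the sign of its core for $\tS_n$, and the opposite sign for $\tA_n$, so
that the crossover cases are included.

The conjecture of Du and Huang is stated over $\Z_p$. In that form it is false
(Example~\ref{ex:ring}), because the sign of the core has to be replaced by a
Clifford algebra attached to the core. With this correction, we do obtain
equivalences over $\Z_p$ for odd $p$. Combining them with \cite{DH}, we prove
the refinement of Brou\'e's conjecture due to Kessar and M. Linckelmann
\cite{KLin} for all blocks of $\tS_n$ and $\tA_n$ (Theorem~\ref{th:broue}).

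The article has three further sections. Section~\ref{sec:gen} shows that a tower
of superalgebras with suitable nil-Hecke elements carries an invertible Rickard
complex (Theorem~\ref{th:tower}). The complex, the reduction to highest weight
modules and the use of an auxiliary abelian category all come from \cite{CR},
and the odd version over a field is the main result of \cite{BK} and \cite{ELV}.
We need a version over a ring in which the sign of the super structure can be
the central involution of $\tS_n$, and we prove it in full. The central step is
an induction which removes one strand at a time. It is in the spirit of the
approach of \cite{ELV}, and uses a computation modelled on \cite{KK}.

In Section~\ref{sec:covers}, we construct such towers inside the group algebras.
For odd $p$, our changes of variable are integral relatives of those in
\cite{KKT} and \cite{BS}. For $p=2$, the spin and non-spin constructions have to
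be made congruent modulo $2$, which is done in Lemma~\ref{lem:g}. The
alternating sum of functors underlying our complex was studied on characters,
for $p=2$, by M. Fayers and E. McDowell \cite{FM}. Section~\ref{sec:cons}
contains the applications.

\section{Generalities}\label{sec:gen}

\subsection{Notation}
In this section, $R$ is a commutative local ring, free of finite rank over
$\Z_p$, with residue field $k$. We fix $\pi\in R$ with $\pi^2=1$. \emph{The
symbol $\pm$ in a formula stands for an unspecified element of
$\{1,-1,\pi,-\pi\}$.} Modules are finitely generated.

A superalgebra is a $\Z/2$-graded $R$-algebra, and $|a|$ is the parity of $a$.
Homogeneous elements $a,b$ \emph{supercommute} if $ab=\pi^{|a||b|}ba$. A
homogeneous morphism of superbimodules satisfies
$f(avb)=\pi^{|f||a|}af(v)b$, and $\Hom$ includes morphisms of both parities.
The parity shift is denoted by $\Pi$. We write $Y\approx Y'$ if $Y$ and $Y'$
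have the same indecomposable summands, with the same multiplicities, up to
parity shifts. Differentials and homotopies are even.

We call a superalgebra \emph{symmetric} if it is free of finite rank over $R$
and has a symmetrizing form vanishing on the odd part. Let $X$ be a bounded
complex of $(A',A)$-superbimodules, projective on each side, where $A$ and $A'$
are symmetric. Then $X^*=\Hom_R(X,R)$ is left and right adjoint to $X$, with
even units and counits. We call $X$ a \emph{Rickard superequivalence} if
$X^*\otimes_{A'}X\simeq A$ and $X\otimes_AX^*\simeq A'$ in the homotopy
categories of superbimodules.

\subsection{Nil-Hecke relations}
Let $\epsilon\in\{1,\pi\}$. The algebra $\NH_a$ has generators
$y_1,\dots,y_a,\tau_1,\dots,\tau_{a-1}$ and relations
\begin{gather}
\tau_j^2=0,\qquad \tau_jy_{j+1}-\epsilon y_j\tau_j=1=
y_{j+1}\tau_j-\epsilon\tau_jy_j,\label{eq:nh1}\\
\tau_j\tau_{j+1}\tau_j=\tau_{j+1}\tau_j\tau_{j+1},\label{eq:nh2}
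\end{gather}
together with $ff'=\epsilon f'f$ for generators $f,f'$ on disjoint strands. Here
$y_j$ is on strand $j$, and $\tau_j$ is on strands $j$ and $j+1$. It is graded
by $\deg y_j=1$, $\deg\tau_j=-1$, and has an anti-automorphism fixing the
generators. Each $\sigma\in\mathfrak S_a$ gives an element $\tau_\sigma$,
defined up to sign. Over $k$, this is the even or the odd nil-Hecke algebra, and
the $y^\alpha\tau_\sigma$ form a basis \cite{EKL}.

Let $\omega_{s,a}=\tau_\sigma$, where $\sigma$ is the longest permutation of
$\{s+1,\dots,a\}$. For $s<j<a$, it is divisible by $\tau_j$, and hence
annihilated by $\tau_j$, on each side. We have
\begin{equation}\label{eq:omega}
\omega_{s,a}=\pm\omega_{s+1,a}\tau_{s+1}\cdots\tau_{a-1}
=\pm\tau_{s+1}\cdots\tau_{a-1}\omega_{s,a-1}.
\end{equation}
By induction on $t$, each of $y_j^t\tau_j\pm\tau_jy_{j+1}^t$ and
$y_{j+1}^t\tau_j\pm\tau_jy_j^t$, for a suitable sign, has the form
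\begin{equation}\label{eq:slide}
\sum_{c+c'=t-1}\pm y_j^cy_{j+1}^{c'}.
\end{equation}

\begin{lemma}\label{lem:nh}
Let $\omega=\omega_{s,a}$ with $s<a$.
\begin{enumerate}
\item[(i)] For $s<j\le j'\le a$, the element
$\omega y_j^t\tau_j\cdots\tau_{j'-1}$ is zero if $t<j'-j$. Otherwise it equals
$\omega f$, where $f$ is a homogeneous polynomial in $y_j,\dots,y_{j'}$ of degree
$t-j'+j$, in which $y_{j'}^{t-j'+j}$ has coefficient $\pm1$.
\item[(ii)] If $y^\delta=y_{s+1}^{a-s-1}y_{s+2}^{a-s-2}\cdots y_{a-1}$, then
$\omega y^\delta\omega=\pm\omega$. So the left and right ideals generated by
$\omega$ are generated by idempotents $\pm y^\delta\omega$ and
$\pm\omega y^\delta$.
\item[(iii)] If $H$ is a $k$-algebra with a homomorphism $\NH_a\to H$, then
$(f_t)\mapsto\sum_tf_ty_{s+1}^t$ is a bijection from
$\bigoplus_{0\le t<a-s}H\omega$ to $H\omega_{s+1,a}$. The same holds with left
and right exchanged.
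\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:slide}, we have
$\omega y_j^t\tau_j=\omega\sum\pm y_j^cy_{j+1}^{c'}$, and $y_j$ commutes up to
sign with the remaining $\tau$'s. So (i) follows by induction. For (ii), use the
first expression in \eqref{eq:omega} for the right-hand factor $\omega$.
Induction on $a-s$ gives
$\omega y^\delta\omega=\pm\omega y_{s+1}^{a-s-1}\tau_{s+1}\cdots\tau_{a-1}$,
which is $\pm\omega$ by (i).

In (iii), let $t$ be maximal with $f_t\ne0$. By (i), multiplying the sum on the
right by $\tau_{s+1}\cdots\tau_{s+t}$ gives $\pm f_t$, so the map is injective.
It suffices to prove surjectivity for $s=0$ and $H=\NH_a$. Over the polynomials
in the $y_j$, the module $H\omega$ is free on $\omega$, and $H\omega_{1,a}$ is
free on the $\tau_j\cdots\tau_1\omega_{1,a}$ with $0\le j<a$. These have the
same degrees as the $\omega y_1^t$, so the graded dimensions agree.
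\end{proof}

\subsection{Towers and Rickard complexes}
Let $A_j$ ($j\in\Z$) be symmetric superalgebras, almost all zero, with even
homomorphisms $A_j\to A_{j+1}$ which need not be unital. Write $1_j$ for the
identity of $A_j$, and for its images. We consider the superbimodules
$F=\bigoplus_jA_{j+1}1_j$ and $E=\bigoplus_j1_jA_{j+1}=F^*$, and denote their
tensor products by juxtaposition.

\begin{definition}\label{def:tower}
The family $(A_j)$ is a \emph{tower} if the following hold.
\begin{enumerate}
\item[(T1)] $F$ is projective as a right module.
\item[(T2)] There are elements $y_{j+1}\in1_jA_{j+1}1_j$ and
$\tau_{j+1}\in1_jA_{j+2}1_j$, all of the same parity $|y|$, which supercommute
with $A_j$. They satisfy \eqref{eq:nh1} and \eqref{eq:nh2}, with
$\epsilon=\pi^{|y|}$, in the algebras $1_jA_{j+a}1_j$.
\item[(T3)] There is $\zeta\in R$, with $\zeta=0$ if $p$ is odd, such that every
$y_j-\zeta$ is topologically nilpotent.
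\item[(T4)] There are integers $\lambda_j$, with $\lambda_{j+1}=\lambda_j-2$,
such that
\[EF1_j\oplus A_j^{\max(-\lambda_j,0)}\approx
FE1_j\oplus A_j^{\max(\lambda_j,0)}.\]
\end{enumerate}
\end{definition}

The remaining nil-Hecke relations follow from the supercommutation in (T2). Fix
$m$ with $A_m\neq0$ and $\lambda_m\ge0$, and put $l=m+\lambda_m$. For $s\le m$,
define
\begin{equation}\label{eq:theta}
\Theta^s=A_l\omega_{s,l}\otimes_{A_s}\omega_{s,m}A_m,
\end{equation}
where the $\omega$'s are formed in $1_sA_l1_s$ and $1_sA_m1_s$. By
Lemma~\ref{lem:nh}(ii), this is a direct summand of
$A_l1_s\otimes_{A_s}1_sA_m=F^{l-s}E^{m-s}1_m$. The rule
$f\otimes f'\mapsto f\otimes f'$ defines an even morphism
$d:\Theta^s\to\Theta^{s+1}$, which is induced by the counit $FE\to1$. Since
$\omega_{s,l}$ ends with $\tau_{s+1}$, and $\omega_{s,m}$ begins with it, and
since $\tau_{s+1}\in A_{s+2}$, we have $d^2=0$.

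\begin{theorem}\label{th:tower}
The unit $A_m\to\Theta^*\otimes_{A_l}\Theta$ is a homotopy equivalence. In
particular, $A_l\ne0$. If $A_l$ is indecomposable as a superbimodule, then
$\Theta$ is a Rickard superequivalence between $A_m$ and $A_l$.
\end{theorem}

The proof occupies the next two subsections.

\subsection{Highest weight modules}
Let $G_j$ be the sum of the $F^aE^b1_m$ with $a-b=j-m$. Let $\cP_j$ be the
category of summands of finite sums of copies of $G_j$ and $\Pi G_j$. By (T4),
$E$ and $F$ preserve $\bigoplus_j\cP_j$. Let $\cC_j$ be the category of right
supermodules over the finite-dimensional algebra $\End(G_j)\otimes_Rk$.

The functor $\Hom(G_j,-)\otimes_Rk$ identifies $\cP_j$, with its morphism spaces
tensored by $k$, with a generating family of projective objects of $\cC_j$.
Hence each summand of a product of $E$'s and $F$'s induces a right exact functor
on $\cC=\bigoplus_j\cC_j$. Morphisms of superbimodules induce supernatural
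transformations, and identities between them are preserved. In particular, $E$
and $F$ are biadjoint on $\cC$, hence exact, and (T4) holds on $\cC$.

If $p=2$, then $\pi=1$ in $k$. In this case we forget all gradings in $\cC$, and
replace $y_j$ by $y_j-\zeta$. This does not affect the relations, and the $y_j$
now act nilpotently for every $p$.

Let $N\in\cC_j$ be simple with $EN=0$ and $n=\lambda_j\ge0$. Put
$H_a=\End(F^aN)$ and $D=H_0$. Nonzero homogeneous elements of $D$ are
invertible. By (T4) and induction, $EF^aN$ is always a summand of a sum of
shifts of $F^{a-1}N$, and
\begin{equation}\label{eq:EFN}
EF^aN\approx(F^{a-1}N)^{a(n-a+1)}\qquad(1\le a\le n).
\end{equation}
By adjunction, $H_a$ is then a free right $H_{a-1}$-module of rank $a(n-a+1)$,
so that
\begin{equation}\label{eq:dim}
\dim H_a=a!\,\frac{n!}{(n-a)!}\dim D\qquad(0\le a\le n).
\end{equation}
A homogeneous element $x$ supercommuting with $A_j$ acts on $F^a1_j$ by
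$f\mapsto\pi^{|x||f|}fx$. In this way, $y_{j+c}$ and $\epsilon\tau_{j+c}$ give
elements of $H_a$, which we rename $y_c$ and $\tau_c$. They satisfy the
relations of $\NH_a$, and they supercommute with $H_{c-1}$.

\begin{lemma}\label{lem:H}
Let $0\le a\le n$.
\begin{enumerate}
\item[(i)] $H_a$ is generated by $D$ and the image of $\NH_a$, and $y_1^n=0$.
\item[(ii)] We have $F^aN\approx N_a^{\,a!}$ for an object $N_a$ whose
endomorphism algebra is local (in the graded sense) and of dimension
$\binom na\dim D$.
\item[(iii)] Let $s<n$ and $t\ge\max(n-2s,0)$. Then $H_s\tau_sH_s$, read as $0$
if $s=0$, contains an element $y_{s+1}^t+\sum_{t'<t}y_{s+1}^{t'}f_{t'}$ with
$f_{t'}\in H_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:nh}(iii), $H_n$ is the direct sum of the
$y^\alpha\omega_{0,n}H_n$ with $\alpha_c\le n-c$, and left multiplication by
$y^\alpha$ is injective on $\omega_{0,n}H_n$. In particular,
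$\omega_{0,n}\ne0$. Consider a nontrivial homogeneous relation
$\sum y^\alpha\tau_\sigma f_{\alpha,\sigma}=0$ in $H_n$, with such $\alpha$ and
with $f_{\alpha,\sigma}\in D$. Take $\sigma$ of minimal length among those which
occur, and multiply on the right by $\tau_{\sigma^{-1}\sigma_0}$, where
$\sigma_0$ is the longest element. We get
$\sum_\alpha\pm y^\alpha\omega_{0,n}f_{\alpha,\sigma}=0$, a contradiction.

So the $y^\alpha\tau_\sigma$ with $\sigma\in\mathfrak S_a$ and
$\alpha_c\le n-c$ are independent over $D$ in $H_a$. By \eqref{eq:dim}, they
form a basis. Finally, $y_1$ is nilpotent and $H_1$ has rank $n$ over $D$, so
$y_1^n=0$.

(ii) Let $N_a$ be the image of the idempotent $e=\pm y^\delta\omega_{0,a}$. The
decomposition follows from Lemma~\ref{lem:nh}(iii), and the dimension from
\eqref{eq:dim}. The algebra $e\NH_ae$ is spanned by the elements
$y^\delta\omega_{0,a}y^\alpha\omega_{0,a}$. By Lemma~\ref{lem:nh}(i), it has no
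negative degrees, and its part of degree zero is $ke$. Elements of large degree
act as zero, so $eH_ae$ is $D$ modulo a nilpotent ideal.

(iii) For $s=0$, use $y_1^n=0$. For $s>0$, let $f$ be the element given by
induction for $s-1$ and $t+2$. The braid relation gives
$\tau_sf\tau_s\in H_s\tau_sH_s$. Two applications of \eqref{eq:slide} show that,
modulo $H_s\tau_sH_s$, the element $\tau_sy_s^c\tau_s$ is $\pm y_{s+1}^{c-2}$
plus terms of lower degree in $y_{s+1}$. It is zero modulo $H_s\tau_sH_s$ if
$c\le1$. The result follows.
\end{proof}

Fix $1\le b\le n$, and write
\[
\theta_j=\tau_j\cdots\tau_{b-1},\qquad M_s=\omega_{s,b}H_b,\qquad
M'_s=\omega_{s,b-1}H_{b-1},
\]
with $\theta_b=1$ and $M'_{-1}=M'_b=0$. By \eqref{eq:omega}, for $s<b$ we have
$\theta_{s+1}y_b^tM'_s=\omega_{s,b}y_b^tH_{b-1}$.

\begin{lemma}\label{lem:mackey}
Let $0\le s\le b$ and $s+b\le n$. Then
\[
M_s=H_s\theta_sM'_{s-1}\oplus\bigoplus_{t=0}^{n-b-s}\theta_{s+1}y_b^tM'_s .
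\]
The first summand is isomorphic to $H_s\otimes_{H_{s-1}}M'_{s-1}$ and the others
to $M'_s$, by the obvious maps, up to parity shift. Moreover, if $s<b$ and
$f\in M'_s$, then
\begin{equation}\label{eq:star}
\theta_{s+1}y_b^tf\in\pm y_{s+1}^t\theta_{s+1}f\pm\theta_{s+2}y_b^{t-1}f
+\sum_{t'<t-1}\theta_{s+2}y_b^{t'}M'_{s+1}.
\end{equation}
The signs do not depend on $f$, and only the first term occurs if $t=0$ or
$s+1=b$.
\end{lemma}

\begin{proof}
The case $s=b$ is trivial, so let $s<b$. By Lemma~\ref{lem:H}(i) and induction
on the length of $\sigma$, we have $H_b=\sum_{j,t}y_j^t\theta_jH_{b-1}$. If
$j\le s$, then $\omega_{s,b}y_j^t\theta_j$ lies in
$H_s\omega_{s,b}\theta_s=H_s\omega_{s-1,b}$, and so in the first summand. If
$j>s$, it lies in $\sum_{t'}\omega_{s,b}y_b^{t'}H_{b-1}$, by
Lemma~\ref{lem:nh}(i).

Now let $t>n-b-s$, and take the element $f$ of Lemma~\ref{lem:H}(iii) with
leading exponent $t+b-1-s\ge n-2s$. Since $f\in H_s\tau_sH_s$, the product
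$\omega_{s,b}f\theta_{s+1}$ lies in the first summand. By
Lemma~\ref{lem:nh}(i), it equals $\pm\omega_{s,b}y_b^t$ modulo
$\sum_{t'<t}\omega_{s,b}y_b^{t'}H_{b-1}$. So the listed subspaces span $M_s$.

By Lemma~\ref{lem:nh}(iii), $\dim M_s=\dim H_b/(b-s)!$, and similarly for
$M'_s$. Directness and the isomorphisms now follow from \eqref{eq:dim} and the
identity
\[
b(n-b+1)=s(n-s+1)+(b-s)(n-b-s+1).
\]

For \eqref{eq:star}, we may take $f=\omega_{s,b-1}$. The left side is then
$\pm\omega_{s+1,b}\theta_{s+1}y_b^t$. By \eqref{eq:slide},
\[
\theta_{s+1}y_b^t=\pm y_{s+1}^t\theta_{s+1}+\sum_{j=s+1}^{b-1}\ \sum_{c+c'=t-1}
\pm y_{j+1}^{c'}\theta_{j+1}\cdot\tau_{s+1}\cdots\tau_{j-1}y_j^c .
\]
Multiply on the left by $\omega_{s+1,b}$ and apply Lemma~\ref{lem:nh}(i). The
term indexed by $(j,c')$ has degree at most $c'-(b-1-j)$ in $y_b$. This bound is
$t-1$ only for $j=b-1$ and $c=0$, which gives the second term of
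\eqref{eq:star}.
\end{proof}

Let $C(a,b)$ be the complex with terms
$H_a\omega_{s,a}\otimes_{H_s}\omega_{s,b}H_b$, for $0\le s\le\min(a,b)$, and
with the differential $f\otimes f'\mapsto f\otimes f'$.

\begin{proposition}\label{prop:exact}
If $a+b\le n$, the cohomology of $C(a,b)$ is concentrated in degree $0$, and has
dimension $\dfrac{n!}{(n-a-b)!}\dim D$.
\end{proposition}

\begin{proof}
For $b=0$, the complex is $H_a\omega_{0,a}$, and the result is clear. Let
$b\geq 1$. Lemma~\ref{lem:mackey} decomposes the term of degree $s$ as
$\Sigma^s\oplus\bigoplus_{t\le n-b-s}Q^s_t$, where
\[
\Sigma^s\cong H_a\omega_{s,a}\otimes_{H_{s-1}}M'_{s-1},\qquad
Q_t^s\cong C(a,b-1)^s .
\]
Since $\theta_s=\tau_s\theta_{s+1}$, we have $d\Sigma^s\subseteq\Sigma^{s+1}$.
By \eqref{eq:star}, the spaces $K_r^s=\Sigma^s\oplus\bigoplus_{t+s<r}Q_t^s$
therefore form a subcomplex $K_r$, for $a\le r\le n-b+1$. The last of these is
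$C(a,b)$.

Again by \eqref{eq:star}, each $K_{r+1}/K_r$ is isomorphic to $C(a,b-1)$. Indeed,
the parity of $\theta_{s+1}y_b^{r-s}$ does not depend on $s$, so the
differentials agree up to a sign in each degree.

The component $Q_t^s\to\Sigma^{s+1}$ of $d$ is
$f\otimes f'\mapsto\pm fy_{s+1}^t\otimes f'$. By Lemma~\ref{lem:nh}(iii), these
components give a bijection $\bigoplus_{t<a-s}Q_t^s\to\Sigma^{s+1}$. As
$\Sigma^0=0$, it follows that $K_a$ is acyclic. So, modulo an acyclic
subcomplex, $C(a,b)$ is filtered by $n-a-b+1$ copies of $C(a,b-1)$. We conclude
by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:tower}}
Let $X$ be the cone of the unit $A_m\to\Theta^*\otimes_{A_l}\Theta$. It is a
bounded complex in $\cP_m$.

\emph{Step 1. If $N$ is simple, $EN=0$ and $F^aN\in\cC_m$, then $XF^aN$ is
contractible.} With the notation above, $n=\lambda_m+2a$. Put $b=n-a$. For
$0\le s\le a$, the object $E^{a-s}F^aN$ is a sum of shifts of $F^sN$, by
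\eqref{eq:EFN}. Hence there is an isomorphism
\[
H_a\otimes_{H_s}H_b\longrightarrow\Hom(F^bN,F^{b-s}E^{a-s}F^aN),\qquad
f\otimes f'\longmapsto F^{b-s}(f^\flat)\circ f',
\]
where $f^\flat:F^sN\to E^{a-s}F^aN$ corresponds to $f$ under adjunction. The
counit becomes $f\otimes f'\mapsto f\otimes f'$. Up to sign, the action of
$\omega$ on $F^{b-s}$ becomes left multiplication on $f'$, and its action on
$E^{a-s}$ becomes right multiplication on $f$. So, up to a shift of degrees,
\[\Hom(F^bN,\Theta F^aN)\cong C(a,b).\]

This is a bounded complex of projective $H_b$-modules. By
Proposition~\ref{prop:exact}, it is exact except in its lowest degree, so it is
homotopy equivalent to its cohomology, which has dimension $n!\dim D$. Since
$\dim\Hom(F^bN,N_b)=n!\dim D/a!$, we deduce that $\Theta N_a$ is homotopy
equivalent to $N_b$, up to shifts of degree and parity.

The terms of $Z=\Theta^*\Theta N_a$ are sums of shifts of $N_a$. So
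$\Hom(N_a,Z)$ is a bounded complex of free modules over the local algebra
$\End(N_a)$. By adjunction, its cohomology is $\End(N_b)$, in degree $0$. A
minimal complex of free modules over a finite-dimensional local algebra has
nonzero cohomology in both of its extreme degrees. Since
$\dim\End(N_a)=\dim\End(N_b)$, it follows that $Z\simeq N_a$, up to parity.

The unit $N_a\to Z$ is thus a homogeneous endomorphism of $N_a$, so it is
invertible or nilpotent. Its image under $\Theta$ is a split monomorphism of a
nonzero object, by the triangle identity. Hence it is invertible, and $XN_a$ is
contractible.

\emph{Step 2. $XM$ is acyclic for every $M\in\cC_m$.} Otherwise, $Y=X^*XM$ is
nonzero in $D^b(\cC_m)$. Take $a$ maximal with $E^aY\neq0$, and a simple
subobject $N$ of the lowest nonzero cohomology of $E^aY$. Then $EN=0$ and, for
some $t$,
\[
0\ne\Hom_{D^b}(N,E^aY[t])=\Hom_{D^b}(XF^aN,XM[t]).
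\]
This contradicts Step 1.

\emph{Step 3.} Taking for $M$ the image of $A_m$, we see that
$\Hom(G_m,X)\otimes_Rk$ is acyclic. Now $\Hom(G_m,X)$ is a bounded complex of
projective $\End(G_m)$-supermodules, so it is contractible by Nakayama's lemma.
Hence $X$ is contractible, which proves the first assertion.

Finally, let $Z'$ be the cone of the counit $\Theta\Theta^*\to A_l$. The first
assertion gives $\Theta^*Z'\simeq0$. Since $\Theta^*$ is also left adjoint to
$\Theta$, the connecting morphism $Z'\to\Theta\Theta^*[1]$ vanishes. Thus
$A_l\simeq\Theta\Theta^*\oplus Z'$, and $\Theta\Theta^*\not\simeq0$. If $A_l$ is
indecomposable, then $Z'\simeq0$. \qed

\section{Double covers of the symmetric and alternating groups}\label{sec:covers}

\subsection{Notation and blocks}\label{sub:blocks}
The group $\tS_n$ is generated by a central involution $z$ and elements
$t_1,\dots,t_{n-1}$, with relations
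\[
t_j^2=\kappa,\qquad t_jt_{j+1}t_j=t_{j+1}t_jt_{j+1},\qquad
t_jt_{j'}=zt_{j'}t_j\quad(|j-j'|>1).
\]
Here $\kappa\in\{1,z\}$ is fixed once and for all, so both double covers are
included. We grade the group algebra by making the $t_j$ odd. The even part of a
superalgebra $B$ is denoted by $B^{\ev}$.

If $p$ is odd, we put $R=\cO=\Z_p$, $\pi=-1$ and $\cT_n=\cO\tS_n/(z+1)$. If
$p=2$, we put $\cO=W(\F_4)$, $R=\cO\langle z\rangle$, $\pi=z$ and
$\cT_n=\cO\tS_n$. In both cases, $R$ is local and $\cT_n$ is a symmetric
$R$-superalgebra in which $z=\pi$.

The Jucys--Murphy elements are defined by $x_1=0$ and
$x_{j+1}=\pi t_jx_jt_j^{-1}+t_j$. The element $x_{j+1}$ is odd and supercommutes
with $\cT_j$, and
\begin{equation}\label{eq:hecke}
x_{j+1}t_j-\pi t_jx_j=\kappa=t_jx_{j+1}-\pi x_jt_j .
\end{equation}
We put $u_j=x_j^2$.

We recall the following facts; see \cite{Kl}, and also
\cite{Humphreys,Cabanes,Nazarov}. For $p=2$, a \emph{label} is a partition, the
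residue $i\in\{0,1\}$ of a node is the usual one, and we put $q_i=i$. For
$p=2\ell+1$, a label is a strict partition, a node in column $j$ has residue
$i\in\{0,\dots,\ell\}$ if $j\equiv i+1$ or $j\equiv-i\pmod p$, and we put
$q_i=\kappa\, i(i+1)/2$. The \emph{content} of a label is the multiset of its
residues. A \emph{core} is a $2$-core or a $\bar p$-core respectively.

The indecomposable summands of the superbimodule $\cT_n$ are the superblocks
$B_{\gamma,w}$, where $\gamma$ is a core and $n=|\gamma|+pw$. They correspond
bijectively to the contents of the labels of size $n$. On $B_{\gamma,w}$, the
simultaneous eigenvalues of $u_1,\dots,u_n$, modulo the maximal ideal, are
sequences $q_{i_1},\dots,q_{i_n}$ such that $\{i_1,\dots,i_n\}$ is this content.
If $w>0$, then $B_{\gamma,w}$ and $B_{\gamma,w}^{\ev}$ are blocks of $\tS_n$ and
$\tA_n$, and remain so after extension of scalars.

For odd $p$, let $\chi_\nu$ be the spin character labelled by $\nu$ if there is
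only one, and $(\xi^++\xi^-)/\sqrt2$ if there are two, say $\xi^+$ and $\xi^-$.
The $\chi_\nu$ are orthonormal. The restriction of $\chi_\nu$ is a linear
combination of the $\chi_\mu$ such that $\mu$ is obtained by removing one node.
The coefficient is $1$ if this node is in the first column, and $\sqrt2$
otherwise. For $p=2$, we let $\chi_\nu$ be the ordinary character of
$\mathfrak S_n$, so that all the coefficients are $1$.

We say that a residue $i$ is of \emph{Clifford type} if $p$ is odd and $i\ne0$.
Let $\mathsf E$ and $\mathsf F$ denote restriction and induction, cut down to
nodes of residue $i$. Define $h_i(\nu)$ to be
$\|\mathsf F\chi_\nu\|^2-\|\mathsf E\chi_\nu\|^2$, divided by $2$ if $i$ is of
Clifford type.

\begin{lemma}\label{lem:cores}
The number $h_i(\nu)$ depends only on the core of $\nu$, and decreases by $2$
when an $i$-node is added. For every core $\gamma'\neq\emptyset$, there are a
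residue $i$ and a core $\gamma$ with the following properties. We have
$h:=h_i(\gamma)>0$ and $|\gamma'|=|\gamma|+h$, and any label whose content is
that of $B_{\gamma,w}$ with $h$ further $i$-nodes has core $\gamma'$.
\end{lemma}

\begin{proof}
If $p=2$, then $h_i=\delta_{i0}-2n_i+2n_{1-i}$, where $n_i$ is the number of
$i$-nodes. On the staircase with $r$ rows, it equals $r+1$ if $r\equiv i\pmod 2$,
and $-r$ otherwise. So $h_i$ determines the core, and we take for $\gamma$ the
staircase preceding $\gamma'$.

Let $p$ be odd. For $1\le a\le\ell$, let $r_a$ be the number of parts congruent
to $a$ modulo $p$, minus the number congruent to $-a$. The vector
$r\in\Z^\ell$ depends only on the core. It parametrizes the cores, with
$|\gamma|=\sum_a\bigl(ar_a+p\binom{r_a}2\bigr)$.

Let $m_j\in\{0,1\}$ be the multiplicity of the part $j$. Column $j\geq2$
contributes $2(m_{j-1}-m_j)$ to the difference of norms for its residue, and
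column $1$ contributes $1-2m_1$. Hence
\[
h_0=1-2r_1,\qquad h_i=r_i-r_{i+1}\quad(0<i<\ell),\qquad h_\ell=r_\ell .
\]
In these three cases, adding an $i$-node adds $\mathbf e_1$,
$\mathbf e_{i+1}-\mathbf e_i$ or $-2\mathbf e_\ell$ to $r$. So $r$ is a function
of the content. Adding $h_i$ such nodes replaces $r_1$ by $1-r_1$, exchanges
$r_i$ and $r_{i+1}$, or negates $r_\ell$. In each case, it changes the size of
the core by $h_i$. If $r\neq0$, then some $h_i$ is negative, and we apply the
corresponding reflection to $\gamma'$ to define $\gamma$.
\end{proof}

\subsection{Nil-Hecke elements}
Fix a residue $i$, and put $q=q_i$. Let $\cH_a$ be the $R$-superalgebra with odd
generators $x_1,\dots,x_a,t_1,\dots,t_{a-1}$, subject to $t_j^2=\kappa$, the
braid relations, \eqref{eq:hecke}, and supercommutation on disjoint strands. It
maps to $\cT_{m+a}$ by shifting indices.

The $x^\alpha t_\sigma$ form a basis of $\cH_a$. They clearly span. If
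$m\ge|\alpha|$, the image of $x^\alpha t_\sigma$ involves permutations moving
$|\alpha|$ of the first $m$ letters, and none moving more. Each of them has
coefficient $\pm1$ and determines $(\alpha,\sigma)$, which gives independence.

Write $u=u_1$, $v=u_2$, $t=t_1$ and $L_0=x_2+\pi x_1$. By \eqref{eq:hecke}, we
have
\begin{equation}\label{eq:ut}
vt-tu=tv-ut=\kappa L_0 .
\end{equation}
It follows that symmetric polynomials in the $u_j$ are central. It also follows
that $\phi=(u-v)t+\kappa L_0$ satisfies
\begin{equation}\label{eq:phi}
\phi x_1=\pi x_2\phi,\qquad\phi x_2=\pi x_1\phi,\qquad
\phi^2=L_0^2-\kappa(u-v)^2 .
\end{equation}

Let $\widehat\cH_a$ be the completion of $\cH_a$ at $u_1=\dots=u_a=q$. Let $P_a$
be its subalgebra generated by $S_a=R[[u_1-q,\dots,u_a-q]]$ and the $x_j$. Then
$\widehat\cH_a$ is free over $P_a$ on the $t_\sigma$. The $u_j-u_{j'}$ are not
zero divisors, so we may invert them in computations.

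The subring $Q=S_2+(1+\pi)x_1x_2S_2$ is central in $P_a$ for every $a\geq 2$. On
$Q$, a bar denotes the exchange of the two indices, so that
$\phi f=\bar f\phi$.

\begin{lemma}\label{lem:norm}
Let $S=\cO[[\xi-\xi_0,\bar\xi-\xi_0]]$ with $\xi_0\in\cO$, and let a bar denote
the exchange of $\xi$ and $\bar\xi$. Let $0\neq c\in\cO$ be such that $c\xi$
lies in the maximal ideal. If $W=\bar W$ and $W\equiv1\bmod c(\xi-\bar\xi)$,
then $W=G\bar G$ with $G\equiv1\bmod c(\xi-\bar\xi)$.
\end{lemma}

\begin{proof}
By symmetry, $W=1+c(\xi-\bar\xi)^2W_1$ with $W_1=\bar W_1$. The equation
$f-c\xi\bar\xi f^2=W_1$ has a solution $f=\bar f$, which is $W_1$ times a power
series in $c\xi\bar\xi W_1$. Take $G=1+c(\xi-\bar\xi)\xi f$.
\end{proof}

We use this with $(\xi,c)=(u-q,1)$, and with $(\xi,c)=(x_1,2)$ when $p=2$. In
the second case, the formula shows that $G$ is even if $W$ is even.

\begin{lemma}\label{lem:g}
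Suppose that $p=2$ or $i=0$. There are units $\eta\in\cO[[u-q]]$ and $g\in Q$
with the following properties. Put $y_j=x_j\eta(u_j)$ and $L=y_2+\pi y_1$. Then
$y_1^2-y_2^2$ is the product of $u-v$ by a unit, and
\[
g\bar gL^2=\phi^2,\qquad gL\equiv\kappa L_0\bmod(u-v)P_2 .
\]
\end{lemma}

\begin{proof}
We first specialize at $\pi=-1$, and write $\kappa_-$ for the value of $\kappa$.
By Hensel's lemma, there are coordinates $\alpha,\beta$, congruent to $i$ modulo
the maximal ideal, with
\[\kappa_-u=\alpha(1+2\alpha),\qquad\kappa_-v=\beta(1+2\beta).\]
Then
\[
\phi^2=u+v-\kappa_-(u-v)^2=
\kappa_-(\alpha+\beta)(1+\alpha+\beta)\bigl(1-4(\alpha-\beta)^2\bigr),
\]
and the last two factors are units. Choose $f\in\cO[[\alpha^2-i]]$ with
$f-f^2=\alpha^2$ and $1-f$ a unit. This is again possible by Hensel's lemma; for
$p=2$ and $i=1$, it is the point where we need $\F_4$. Put
\[
\eta=\frac{1+\alpha-f}{1+2\alpha}.
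\]
Since $(1+\alpha-f)^2=(1+2\alpha)(1-f)$, the series $\eta$ is a unit, and
$y_1^2=\kappa_-\alpha(1-f)$. As $f$ is a function of $\alpha^2$, the elements
$y_1^2-y_2^2$ and $L^2=y_1^2+y_2^2$ are unit multiples of $\alpha-\beta$ and
$\alpha+\beta$. Note that $\alpha-\beta$ is a unit multiple of $u-v$.

So $W=\eta(u)\eta(v)\phi^2/L^2$ is a symmetric unit of $\cO[[u-q,v-q]]$, and it
equals $1$ when $u=v$. Write $W=G\bar G$ by Lemma~\ref{lem:norm}. Then
$g_-=\kappa_-\eta(u)^{-1}G$ has the required properties at $\pi=-1$. This
completes the proof for odd $p$.

Let $p=2$, and specialize at $\pi=1$. Then $P_2$ becomes
$\cO[[x_1-i,x_2-i]]$, and $\phi^2=L_0^2(1-(x_1-x_2)^2)$. The quotient
\[L/L_0=\eta(v)+x_1\frac{\eta(u)-\eta(v)}{x_1+x_2}\]
is an even symmetric unit, congruent to $\eta(u)$ modulo $x_1-x_2$. So
$G_1=\kappa_-g_-L/L_0$ is even and congruent to $1$ modulo $x_1-x_2$.

The two specializations of $P_2$ agree modulo $2$, and $L_0$ is not a zero
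divisor modulo $2$. Hence $G_1\bar G_1\equiv1-(x_1-x_2)^2\bmod 2$. By
Lemma~\ref{lem:norm}, there is an even $G_2\equiv1\bmod 2(x_1-x_2)$ with
\[
G_1\bar G_1G_2\bar G_2=1-(x_1-x_2)^2 .
\]
Put $g_+=\kappa_-g_-G_2$. Then $g_+L=G_1G_2L_0$, so $g_+$ has the required
properties at $\pi=1$.

Finally, $g_+-g_-$ is even and divisible by $2$. So
$g=g_-+(1+\pi)(g_+-g_-)/2$ is a unit of $Q$ which specializes to $g_+$ and
$g_-$. The equation for $g$ holds because it holds at both specializations. So
does the congruence, because $u-v$ is not a zero divisor modulo $2$.
\end{proof}

If $i$ is of Clifford type, then $q$ is a unit. In this case we put
$\rho(u)=(u/q)^{1/2}\in1+(u-q)\cO[[u-q]]$ and $c_j=x_j\rho(u_j)^{-1}$. The $c_j$
anticommute, and $c_j^2=q$.

\begin{proposition}\label{prop:tau}
There are $y\in P_1$ and $\tau\in\widehat\cH_2$ whose translates satisfy
\eqref{eq:nh1} and \eqref{eq:nh2} in $\widehat\cH_3$. If $i$ is of Clifford type,
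they are even and commute with $c_1$ and $c_2$, and $\epsilon=1$. Otherwise,
they are odd, and $\epsilon=\pi$.
\end{proposition}

\begin{proof}
Suppose first that $i$ is not of Clifford type. With the notation of
Lemma~\ref{lem:g}, put
\[
\psi=g^{-1}\phi,\qquad\tau=(y_1^2-y_2^2)^{-1}(\psi-L).
\]
The congruence in that lemma shows that $\tau\in\widehat\cH_2$. By
\eqref{eq:phi}, we have $\psi y_1=\pi y_2\psi$ and $\psi y_2=\pi y_1\psi$, which
gives the last two relations of \eqref{eq:nh1}. Moreover, $\psi$ commutes with
$L$, and $\psi^2=L^2$. So $\tau^2=(y_1^2-y_2^2)^{-2}(L^2-\psi^2)=0$.

Now let $i$ be of Clifford type. The unit $\phi^2/(2q\rho(u)\rho(v))$ equals $1$
when $u=v$, so it is $G\bar G$ as in Lemma~\ref{lem:norm}. Put
\[
g=-2\kappa q\rho(u)G,\qquad\psi=g^{-1}(c_1-c_2)\phi,\qquad
y=u-q,\qquad\tau=(u-v)^{-1}(\psi-1).
\]
By \eqref{eq:phi}, $\psi$ commutes with $c_1$ and $c_2$, exchanges $u$ and $v$,
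and has square $2q\phi^2/(g\bar g)=1$. Since
$(c_1-c_2)L_0\equiv-2q\rho(u)\bmod u-v$, we have $\tau\in\widehat\cH_2$. The
relations \eqref{eq:nh1} follow as before.

It remains to show that $\Delta=\tau_1\tau_2\tau_1-\tau_2\tau_1\tau_2$ is zero.
Write $\Delta=\sum f_\sigma t_\sigma$ with $f_\sigma\in P_3$. From
\eqref{eq:nh1}, we get $\Delta y_1=\epsilon y_3\Delta$ and
$\Delta y_3=\epsilon y_1\Delta$. Let $Y_j=y_j$ in the Clifford case, and
$Y_j=y_j^2$ otherwise. If $\sigma$ has maximal length with $f_\sigma\ne0$, then
\[f_\sigma(Y_{\sigma(1)}-Y_3)=0=f_\sigma(Y_{\sigma(3)}-Y_1).\]
So $\sigma$ is the longest element.

However, $\tau\in\Gamma_{12}t+P_2$ for some $\Gamma_{12}\in P_2$. The coefficient
of the longest element in $\Delta$ is then
$\pm(\Gamma_{12}\Gamma_{13}\Gamma_{23}-\Gamma_{23}\Gamma_{13}\Gamma_{12})$. In
the first case, $\Gamma_{12}\in Q$ is central in $P_3$. In the Clifford case,
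$\Gamma_{12}$ is a central multiple of $c_1-c_2$, and we use
$f(f+f')f'=f'(f+f')f$ for $f=c_1-c_2$ and $f'=c_2-c_3$. So this coefficient
vanishes, and $\Delta=0$.
\end{proof}

\subsection{The tower attached to a residue}
Fix a superblock and a residue $i$. For $j\in\Z$, let $B_j=\cT_jb_j$ be the
superblock of $\cT_j$ whose content differs from that of the given one only in
the number of $i$-nodes. We put $B_j=0$ if there is none, which is the case for
almost all $j$.

If $i$ is not of Clifford type, we put $A_j=B_j$, with the maps
$f\mapsto fb_{j+1}$. Otherwise, choose $M$ with $B_j=0$ for $j\ge M$, and put
\[A_j=B_j\otimes\langle e_{j+1},\dots,e_M\rangle.\]
This is the super tensor product with the Clifford algebra on odd anticommuting
generators of square $q$. The map $A_j\to A_{j+1}$ sends $e_{j+1}$ to
$c_{j+1}b_jb_{j+1}$, and multiplies $B_j$ and the other generators by
$b_jb_{j+1}$. Since $2$ is invertible, $A_j$ is a separable extension of $B_j$.

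\begin{proposition}\label{prop:tower}
The family $(A_j)$ is a tower. If $B_j\ne0$, then $\lambda_j=h_i(\nu)$ for any
label $\nu$ of $B_j$, and $A_j$ is an indecomposable superbimodule.
\end{proposition}

\begin{proof}
Property (T1) is clear, using separability in the Clifford case. The idempotent
$b_jb_{j+a}=b_jb_{j+1}\cdots b_{j+a}$ commutes with the image of $\cH_a$ in
$\cT_{j+a}$. On it, the elements $u_{j+1}-q,\dots,u_{j+a}-q$ are topologically
nilpotent. So $\widehat\cH_a$ maps to $b_jb_{j+a}\cT_{j+a}b_j$, and
Proposition~\ref{prop:tau} gives (T2). For (T3), we take $\zeta=0$, except when
$p=2$ and $i=1$. In that case, we take $\zeta$ such that $\zeta^2$ is congruent
to the constant term of $u\eta(u)^2$.

For (T4), we use the Mackey decomposition $\cT_{j+1}=\cT_j\oplus\cT_jt_j\cT_j$.
The map
\[
\mu:\cT_j\otimes_{\cT_{j-1}}\cT_j\longrightarrow\cT_{j+1},\qquad
f\otimes f'\longmapsto\pi^{|f|}ft_jf',
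\]
is an odd isomorphism onto the second summand (both are zero if $j=0$). By
\eqref{eq:ut},
\[
u_{j+1}\mu(f\otimes f')-\mu(f\otimes u_jf')=
\kappa x_{j+1}ff'+\kappa\pi^{|f|+1}fx_jf'.
\]
Both terms on the right are morphisms which factor through $\cT_j$ or
$\Pi\cT_j$. Modulo the ideal of such morphisms, $\mu$ is therefore an
isomorphism which intertwines the actions of $u_j$ and $u_{j+1}$.

Now take the generalized eigenspaces for $q$, and multiply by $b_j$ on both
sides. By the Krull--Schmidt theorem, $\mathsf{EF}b_j$ and $\mathsf{FE}b_j$ have
the same indecomposable summands up to parity, apart from copies of $B_j$. The
difference between the multiplicities of $B_j$ is found by applying both sides
to $\chi_\nu$. It equals $\|\mathsf F\chi_\nu\|^2-\|\mathsf E\chi_\nu\|^2$. With
Lemma~\ref{lem:cores}, this proves (T4) if $i$ is not of Clifford type.

In the Clifford case, write $A_j=B_j\otimes C$, where $C$ has rank $2r$. The
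product of $C$ with its super opposite is the matrix superalgebra $\End(C)$. So
$Y\mapsto Y\otimes C$ is an equivalence from $B_j$-superbimodules to
$A_j$-superbimodules. This shows that $A_j$ is indecomposable, and that (T4) may
be checked after restriction to $B_j$ on both sides.

The restrictions of $EF1_j$ and $A_j$ are $\approx(\mathsf{EF}b_j)^r$ and
$\approx B_j^{2r}$. Also $FE1_j=Y\otimes C$, where
$Y=B_jb_{j-1}\otimes_{B_{j-1}\otimes\langle e_j\rangle}b_{j-1}B_j$. Since
$\langle e_j\rangle\otimes\langle e_j\rangle\approx\langle e_j\rangle^2$ as
superbimodules, we have $\mathsf{FE}b_j\approx Y^2$. So the restriction of
$FE1_j$ is $\approx(\mathsf{FE}b_j)^r$. The difference of multiplicities found
above is $2h_i(\nu)$, and (T4) follows.
\end{proof}

\subsection{Splendid Rickard equivalences}\label{sub:splendid}
As in \cite[Definition 15.1]{BP}, a Rickard equivalence between blocks is
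\emph{splendid} if its terms are $p$-permutation bimodules with twisted diagonal
vertices. For $p$-permutation bimodules, the condition on vertices means that
they are projective on each side.

For odd $p$, the $p$-permutation property can be checked on $\tA_n\times\tA_m$.
We take this as the definition for the superalgebras $B\otimes C$, where $B$ is
a superblock and $C$ is a Clifford algebra on generators whose squares are
units. We write $A\sim A'$ if there is a splendid Rickard superequivalence.

This relation is transitive. Indeed, for odd $p$, a tensor product over
$B\otimes C$ is a summand of the tensor product over $B^{\ev}$, by separability.
The relation is preserved by tensoring with a Clifford algebra, and
$B\otimes C\sim B\otimes C'$ if $C$ and $C'$ are Morita superequivalent. If
$A\sim A'$, then the ungraded algebras are splendidly Rickard equivalent. So are
$A^{\ev}$ and $A'^{\ev}$ if $A$ and $A'$ contain odd units, by means of the even
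part of the complex.

For odd $p$ and a core $\gamma$, let $C_\gamma$ be the Clifford algebra over
$\Z_p$ having one generator of square $q_i$ for each node of $\gamma$ of residue
$i\ne0$.

\begin{theorem}\label{th:main}
Let $\gamma$ be a core, and let $w\ge0$.
\begin{enumerate}
\item[(i)] If $p=2$, then $B_{\gamma,w}\sim B_{\emptyset,w}$ over $W(\F_4)$, by
a complex on which the left and right actions of $z$ agree.
\item[(ii)] If $p$ is odd, then
$B_{\gamma,w}\sim B_{\emptyset,w}\otimes C_\gamma$ over $\Z_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\gamma'$, $\gamma$, $i$ and $h$ be as in Lemma~\ref{lem:cores}. Consider the
tower with $B_m=B_{\gamma,w}$, so that $l=m+h$. By Theorem~\ref{th:tower},
$B_l\ne0$, and hence $B_l=B_{\gamma',w}$. By the same theorem and
Proposition~\ref{prop:tower}, $\Theta$ is a Rickard superequivalence between
$A_m$ and $A_l$.

The term $\Theta^s$ is a summand of $A_l1_s\otimes_{A_s}1_sA_m$, and so, by
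separability, of $A_l1_s\otimes_{B_s}1_sA_m$. In the Clifford case, restrict to
$\tA_l\times\tA_m$. In all cases, we get a sum of summands of the permutation
bimodule $\cO\tS_l\otimes_{\cO\tS_s}\cO\tS_m$. So $\Theta$ is splendid.

If $i$ is not of Clifford type, this gives $B_{\gamma',w}\sim B_{\gamma,w}$.
Otherwise, we tensor with the super opposite of
$\langle e_{l+1},\dots,e_M\rangle$, and obtain
\[B_{\gamma',w}\sim B_{\gamma,w}\otimes\langle e_{m+1},\dots,e_l\rangle.\]
The case $w=0$ shows that the content of $\gamma'$ is that of $\gamma$ with $h$
further $i$-nodes. We conclude by induction on the size of the core.
\end{proof}

For odd $p$, the sign $\sgn(\gamma)$ is $(-1)^{|\gamma|-r}$, where $r$ is the
number of parts of $\gamma$. For $w>0$, we define the \emph{type} of
$B_{\gamma,w}$ to be $\sgn(\gamma)$, and that of $B_{\gamma,w}^{\ev}$ to be
$-\sgn(\gamma)$.

\begin{corollary}\label{cor:main}
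Over $W(\F_{p^2})$, and over any complete discrete valuation ring containing it,
the following blocks are splendidly Rickard equivalent.
\begin{enumerate}
\item[(i)] For $p=2$, any two blocks of $\tS_n$ and $\tS_m$ of the same weight.
\item[(ii)] For $p=2$, any two blocks of $\tA_n$ and $\tA_m$ of the same positive
weight. The same holds for the alternating groups themselves.
\item[(iii)] For odd $p$, any two spin blocks of the same positive weight and the
same type, each belonging to a double cover of a symmetric or of an alternating
group.
\end{enumerate}
Over a large enough ring, such blocks are therefore isotypic and perfectly
isometric.
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow from Theorem~\ref{th:main}(i), by forgetting the
grading, taking even parts, and setting $z=1$.

Let $p$ be odd, and put $B=B_{\emptyset,w}$. No part of a core is divisible by
$p$, so each row contains an odd number of $0$-nodes. The number of generators
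of $C_\gamma$ is thus even if and only if $\sgn(\gamma)=1$. All units of $\Z_p$
are squares in $W(\F_{p^2})$. Hence, over this ring, $B_{\gamma,w}\sim B$ if
$\sgn(\gamma)=1$. If $\sgn(\gamma)=-1$, then
$B_{\gamma,w}\sim B\otimes\langle e\rangle$ and
$B_{\gamma,w}\otimes\langle e\rangle\sim B$, where $e^2=1$.

If $B'$ is a superblock with an odd unit, then $(1+e)/2$ is a full idempotent of
the ungraded algebra $B'\otimes\langle e\rangle$. It gives a splendid Morita
equivalence with $B'^{\ev}$. So every block of weight $w$ and type $1$ is
equivalent to $B$, and every one of type $-1$ to $B^{\ev}$. The last assertion
follows from \cite[Section 15]{BP}.
\end{proof}

\section{Some consequences}\label{sec:cons}

\subsection{Brou\'e's conjecture}

\begin{theorem}\label{th:broue}
Over any complete discrete valuation ring of characteristic $0$ and residue
characteristic $p$, every block of $\tS_n$ or $\tA_n$ with abelian defect group
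is splendidly Rickard equivalent to its Brauer correspondent.
\end{theorem}

\begin{proof}
The case $p=2$ is proved in \cite{DH}, and the non-spin blocks for odd $p$ are
treated in \cite{CR} and \cite{Huang}. Blocks of defect zero are trivial. It
remains to consider $B_{\gamma,w}$ and $B_{\gamma,w}^{\ev}$ for odd $p$ and
$0<w<p$, and it is enough to work over $\Z_p$.

We use two known results. First, a Sylow $p$-subgroup $P$ of the double cover on
the last $pw$ letters is a defect group of both blocks. Their Brauer
correspondents are $B_{\gamma,0}\otimes\mathcal N$ and its even part, where
$\mathcal N=\Z_pN_{\tS_{pw}}(P)/(z+1)$ does not depend on $\gamma$; see
\cite{Cabanes,DH}. Second, the theorem holds over $\Z_p$ for both blocks if
$\gamma$ is a $w$-Rouquier core \cite{DH}. In the notation of the proof of
Lemma~\ref{lem:cores}, this is the case whenever $r_1\geq w$ and
$r_{a+1}-r_a\ge w$ for all $a$; see \cite{KL1}.

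Choose a $w$-Rouquier core $\gamma'$ whose vector $r$ is congruent to that of
$\gamma$ modulo $8$. If $n_i$ counts $i$-nodes, then
\[
n_i(\gamma)=\sum_{a=1}^\ell\Bigl(n_i((a))\,r_a+n_i((p))\binom{r_a}2\Bigr),
\]
so $n_i(\gamma)\equiv n_i(\gamma')\pmod4$. The quadratic form
$\langle q_i,q_i,q_i,q_i\rangle$ is hyperbolic over $\Z_p$, so its Clifford
algebra is a matrix superalgebra. Hence $C_\gamma$ and $C_{\gamma'}$ are Morita
superequivalent.

Theorem~\ref{th:main}(ii) now gives $B_{\gamma,w}\sim B_{\gamma',w}$ and
$B_{\gamma,0}\sim B_{\gamma',0}$. The terms of the second complex are projective
bimodules, because these superblocks have defect zero. Tensoring it with
$\mathcal N$ therefore gives a splendid Rickard superequivalence between
$B_{\gamma,0}\otimes\mathcal N$ and $B_{\gamma',0}\otimes\mathcal N$. We forget
the gradings, or take even parts, and compose with the equivalences of
\cite{DH} for $\gamma'$.
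\end{proof}

\subsection{Morita equivalences between $2$-blocks}
The next result is the analogue for $p=2$ of the reductions of J. Scopes
\cite{Scopes} for symmetric groups and of Kessar \cite{Kessar} for spin blocks.

\begin{corollary}
Let $p=2$ and $w\ge1$. Over $W(\F_4)$, the blocks of weight $w$ of the groups
$\tS_n$ lie in at most $w$ splendid Morita equivalence classes. The same holds
for the groups $\tA_n$.
\end{corollary}

\begin{proof}
Let $\gamma$ be the staircase with $r\ge w-1$ rows, and consider the tower with
$B_m=B_{\gamma,w}$ and $i\equiv r\pmod2$. A label of $B_{m-1}$ would have
$h_i=r+3$, so its core would be the staircase with $r+2$ rows. This has size
$|\gamma|+2r+3>m-1$. Hence $B_{m-1}=0$, and $\Theta$ has only one term. So all
the cores with at least $w-1$ rows give the same class.
\end{proof}

\subsection{The coefficient ring}
We end by showing that $W(\F_{p^2})$ cannot in general be replaced by $\Z_p$ in
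Corollary~\ref{cor:main}.

\begin{example}\label{ex:ring}
Take $\kappa=z$. If $\nu$ is a strict partition of $n$ with $r$ parts and $n-r$
is odd, then by Schur's formula (see \cite[\S4.1]{BG}) the two associate
characters labelled by $\nu$ have field of values
\[\Q\Bigl(\sqrt{(-1)^{(n-r+1)/2}\,\nu_1\cdots\nu_r/2}\,\Bigr).\]
All other irreducible characters of $\tS_n$ are rational.

For $p=2$, consider the blocks $B_{\emptyset,1}$ and $B_{(2,1),1}$ of $\tS_2$ and
$\tS_5$. Their spin characters are labelled by $(2)$ and $(3,2)$. Over $\Q_2$,
their centres are $\Q_2^2\times\Q_2(\sqrt{-1})$ and $\Q_2^2\times\Q_2(\sqrt3)$.

For $p=3$, the cores $(2)$ and $(5,2)$ have the same sign. The blocks
$B_{(2),1}$ and $B_{(5,2),1}$ have labels $(5),(3,2)$ and $(8,2),(5,3,2)$. Over
$\Q_3$, their centres are $\Q_3\times\Q_3(\sqrt3)$ and
$\Q_3\times\Q_3(\sqrt{15})$.

In each case the centres are not isomorphic, so the two blocks are not derived
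equivalent over $\Z_p$. The second pair contradicts the $\Z_p$-form of the
conjecture at the end of the introduction of \cite{DH}.
Theorem~\ref{th:main}(ii) is the corrected statement.
\end{example}

\begin{thebibliography}{99}

\bibitem{BP} R. Boltje and P. Perepelitsky, \emph{$p$-permutation equivalences
between blocks of group algebras}, arXiv:2007.09253.

\bibitem{Broue} M. Brou\'e, \emph{Isom\'etries parfaites, types de blocs,
cat\'egories d\'eriv\'ees}, Ast\'erisque 181--182 (1990), 61--92.

\bibitem{BG} O. Brunat and J.-B. Gramain, \emph{Perfect isometries and
Murnaghan--Nakayama rules}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{BK} J. Brundan and A. Kleshchev, \emph{Odd Grassmannian bimodules and
derived equivalences for spin symmetric groups}, arXiv:2203.14149.

\bibitem{BS} J. Brundan and A. Savage, \emph{Isomeric Heisenberg and Kac--Moody
categorification I}, arXiv:2511.18587.

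\bibitem{Cabanes} M. Cabanes, \emph{Local structure of the $p$-blocks of
$\tilde S_n$}, Math. Z. 198 (1988), 519--543.

\bibitem{CR} J. Chuang and R. Rouquier, \emph{Derived equivalences for symmetric
groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008),
245--298.

\bibitem{DH} Y. Du and X. Huang, \emph{The refined Brou\'e conjecture for RoCK
blocks of double covers of symmetric and alternating groups}, arXiv:2510.02147.

\bibitem{ELV} M. Ebert, A. D. Lauda and L. Vera, \emph{Derived superequivalences
for spin symmetric groups and odd $\mathfrak{sl}_2$-categorifications},
arXiv:2203.14153.

\bibitem{EKL} A. P. Ellis, M. Khovanov and A. D. Lauda, \emph{The odd nilHecke
algebra and its diagrammatics}, Int. Math. Res. Not. (2014), 991--1062.

\bibitem{Enguehard} M. Enguehard, \emph{Isom\'etries parfaites entre blocs de
groupes sym\'etriques}, Ast\'erisque 181--182 (1990), 157--171.

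\bibitem{FM} M. Fayers and E. McDowell, \emph{Spin characters of the symmetric
group which are proportional to linear characters in characteristic $2$}, Ann.
Represent. Theory 2 (2025), 37--83.

\bibitem{Huang} X. Huang, \emph{Descent of splendid Rickard equivalences in
alternating groups}, arXiv:2111.10922.

\bibitem{Humphreys} J. F. Humphreys, \emph{Blocks of projective representations
of the symmetric groups}, J. London Math. Soc. 33 (1986), 441--452.

\bibitem{KK} S.-J. Kang and M. Kashiwara, \emph{Categorification of highest
weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190
(2012), 699--742.

\bibitem{KKT} S.-J. Kang, M. Kashiwara and S. Tsuchioka, \emph{Quiver Hecke
superalgebras}, J. Reine Angew. Math. 711 (2016), 1--54.

\bibitem{Kessar} R. Kessar, \emph{Blocks and source algebras for the double
covers of the symmetric and alternating groups}, J. Algebra 186 (1996),
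872--933.

\bibitem{KLin} R. Kessar and M. Linckelmann, \emph{Descent of equivalences and
character bijections}, in Geometric and topological aspects of the
representation theory of finite groups, Springer, 2018.

\bibitem{KS} R. Kessar and M. Schaps, \emph{Crossover Morita equivalences for
blocks of the covering groups of the symmetric and alternating groups}, J. Group
Theory 9 (2006), 715--730.

\bibitem{Kl} A. Kleshchev, \emph{Linear and projective representations of
symmetric groups}, Cambridge University Press, 2005.

\bibitem{KL1} A. Kleshchev and M. Livesey, \emph{RoCK blocks for double covers of
symmetric groups and quiver Hecke superalgebras}, arXiv:2201.06870.

\bibitem{KL2} A. Kleshchev and M. Livesey, \emph{RoCK blocks for double covers of
symmetric groups over a complete discrete valuation ring}, arXiv:2309.14489.

\bibitem{Nazarov} M. Nazarov, \emph{Young's symmetrizers for projective
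representations of the symmetric group}, Adv. Math. 127 (1997), 190--257.

\bibitem{Rickard} J. Rickard, \emph{Splendid equivalences: derived categories and
permutation modules}, Proc. London Math. Soc. 72 (1996), 331--358.

\bibitem{Scopes} J. Scopes, \emph{Cartan matrices and Morita equivalence for
blocks of the symmetric groups}, J. Algebra 142 (1991), 441--455.

\end{thebibliography}

\end{document}
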